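\documentclass[a4paper]{article}
\usepackage{amssymb,mathtools,amsthm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\diam}{diam}
\newcommand*{\Z}{\mathbf{Z}}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\title{Lamplighter groups, products with cycles and Cayley graphs of asymptotically minimal diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A $d$-regular graph on $n$ vertices has diameter at least $\log_{d-1}n-2$.
Random regular graphs attain this bound asymptotically, but no family of vertex-transitive graphs of fixed degree seems to have been shown to do so.
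We construct, for every $d\geq3$, explicit $d$-regular Cayley graphs of diameter $(1+o(1))\log_{d-1}n$.
The groups are finite lamplighter groups $\Sym(q)\wr\Z/N\Z$, and the generators come from the product of a tree-like Schreier graph with a long cycle.
It follows that the largest Cayley graph of degree $d$ and diameter at most $D$ has $(d-1)^{(1-o(1))D}$ vertices as $D\to\infty$.
As an application we obtain closed hyperbolic surfaces of genus $g$ and diameter $(1+o(1))\log g$ which carry a group of $2g-2$ isometries.
\end{abstract}

\section{Introduction}

A good communication network has few links at each node and short routes between nodes, and it looks the same from every node.
The last requirement has made Cayley graphs a standard model in network theory \cite{AK,ABR}.
How well the first two can be reconciled is the subject of the degree/diameter problem, surveyed in \cite{MS}.

In this paper we show that, when the degree is fixed and the graph is large, symmetry costs nothing in the leading term of the diameter.

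By the Moore bound, a $d$-regular graph on $n$ vertices has diameter at least $\log_{d-1}n-2$.
Bollob\'as and Fernandez de la Vega \cite{BV} proved that a random $d$-regular graph has diameter $(1+o(1))\log_{d-1}n$.
Explicit constructions have lagged behind.
For cubic graphs, with no symmetry required, Jerrum and Skyum \cite{JS} obtained about $1.47\log_2n$, and Capalbo \cite{Cap} about $1.413\log_2n$.

For vertex-transitive graphs even existence is a problem.
The Ramanujan Cayley graphs of Lubotzky, Phillips and Sarnak \cite{LPS} have diameter at most $2\log_{d-1}n+O(1)$, and almost all of their distances are $(1+o(1))\log_{d-1}n$, see \cite{LP,Sar}.
However, Sardari \cite{Sar} showed that the bipartite ones have diameter at least $\frac43\log_{d-1}n-O(1)$.
The experiments in \cite{Sar,RS} indicate that random Cayley graphs of matrix groups of rank one achieve the constant $1$.
To our knowledge, this constant has not been established for any family of vertex-transitive graphs of any fixed degree $d\geq3$.
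The opposite regime, with fixed diameter and growing degree, is a different problem, see \cite{MSSV,SS}.

Our starting point is the work of Grigorchuk, Leemann and Nagnibeda \cite{GLN} on spider-web graphs.
They describe these graphs as tensor products of de Bruijn graphs with cycles, and show that for suitable lengths of the cycle the product is a Cayley graph of a finite lamplighter group.
The case of wrapped butterflies appears already in \cite{ABR}.
In such a graph, a single trip around the cycle suffices to put every lamp in a prescribed state, so that the diameter is logarithmic.
The constant is not optimal, for two reasons.
The trip uses only edges that point forward, and the travel along the cycle is comparable in length to the whole route.

We keep the product with a cycle and change the other factor.
In place of a de Bruijn graph we take a large finite piece of a tree, and we alter the product by a single transposition.
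The resulting permutations generate a lamplighter group whose lamps take values in a large symmetric group.
The lamplighter now spends a long time near each lamp, and uses all the generators at almost their full capacity.
Our main result, Theorem~\ref{ThmMain}, is that for every $d\geq 3$ and $\varepsilon>0$ this gives $d$-regular Cayley graphs of arbitrarily large order $n$ with
\[
\diam\leq(1+\varepsilon)\log_{d-1}n .
\]
This determines the exponential growth rate in the degree/diameter problem for Cayley graphs, and for vertex-transitive graphs, in every fixed degree (Corollary~\ref{CorRate}).
The construction is deterministic.
It says nothing about random Cayley graphs, and we do not optimize how large $n$ has to be in terms of $\varepsilon$.

Some of the ingredients are classical.
Babai, Kantor and Lubotzky \cite{BKL} generate symmetric groups quickly by conjugating one transposition by short words.
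Sorting by transpositions with a common point is the routing method of the star graph \cite{AK}.
Isolating one coordinate of a wreath product by a commutator goes back to \cite{NN}.
Amenable groups whose growth rates approach that of a free group were constructed in \cite{AGG}.
The additional difficulty here is that short words have to reach \emph{every} element of a finite group, and not merely many of them.

Section~\ref{SecPrelim} fixes the notation.
In Section~\ref{SecProduct} we build the generators and identify the group that they generate.
Section~\ref{SecDiam} contains the estimate of the diameter and the main theorem.
In Section~\ref{SecFurther} we extend it to other metrics, apply it to hyperbolic surfaces, and comment on limits and expansion.

\section{Definitions and preliminaries}\label{SecPrelim}

Throughout, $d\geq3$ is fixed and $r=d-2$.
Logarithms are natural unless a base is shown.
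Permutations act on the right.

We denote by $\Cay(d,D)$ the largest order of a $d$-regular Cayley graph of diameter at most $D$.
A $d$-regular graph of diameter at most $D$ has at most
\begin{equation}\label{EqMoore}
1+d\sum_{i=0}^{D-1}(d-1)^i\leq3(d-1)^D
\end{equation}
vertices. This is the Moore bound.

Let
\[
F=\langle a\rangle*\langle b_1\rangle*\dots*\langle b_r\rangle ,
\]
where $a$ has infinite order and each $b_i$ has order $2$. We write $b=b_1$.
The $d$ elements $a,a^{-1},b_1,\dots,b_r$ are the \emph{letters}.
A word is \emph{reduced} if no letter in it is followed by its inverse.
Words are not assumed to be reduced unless we say so, and we apply homomorphisms of $F$ to words in the obvious way.

\begin{definition}
The \emph{height} $h(w)$ of a word $w$ is the sum of the exponents of $a$ in $w$.
An occurrence of a letter in $w$ is \emph{read at height} $h(u)$, where $u$ is the prefix of $w$ that precedes it.
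\end{definition}

The height plays the role that the derangement of a path plays in \cite{GLN}.

\begin{definition}
A \emph{code of length $\ell$} is a non-empty set $\Omega$ of reduced words of length $\ell$ and height $0$, each of which begins with $b$ and ends with $a^{\pm1}$.
Given $\Omega$, a word has \emph{type $(A,B)$} if it is a concatenation, in some order, of at most $A$ words of $\Omega\cup\Omega^{-1}$ and at most $B$ single letters.
\end{definition}

Note that necessarily $\ell\geq4$. There are codes that contain, on the exponential scale, almost all reduced words.

\begin{lemma}\label{LemCode}
For even $\ell\geq4$, the largest code of length $\ell$ has at least $(d-1)^{\ell-4}/\ell^2$ elements.
\end{lemma}
\begin{proof}
Consider reduced words of length $\ell/2$ that begin with $b$ and end with $a^{\pm1}$.
Every reduced word can be extended by at least one of $a$, $a^{-1}$, so there are at least $(d-1)^{\ell/2-2}$ of them.
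Their heights take fewer than $\ell$ values.
Hence at least $(d-1)^{\ell/2-2}/\ell$ of them have the same height $h_0$.
Exchanging $a$ and $a^{-1}$ gives equally many of height $-h_0$.
Concatenate a word of the first kind with a word of the second.
\end{proof}

We will use two standard facts about permutations.
If $z$ and $z'$ lie in different cycles of a permutation, then multiplying it on either side by the transposition $(z\ z')$ merges these two cycles and leaves the others unchanged.
Moreover,
\begin{equation}\label{EqStar}
(z_0\ z_1\ \dots\ z_\nu)=(z_0\ z_1)(z_0\ z_2)\cdots(z_0\ z_\nu).
\end{equation}

\section{Product of a tree-like Schreier graph with a cycle}\label{SecProduct}

In this section and the next, $\Omega$ is a code of length $\ell$, and $m=2\ell$.

\subsection{The tree-like factor}

Let $F_m=\Z/m\Z*\langle b_1\rangle*\dots*\langle b_r\rangle$ be the quotient of $F$ by the relation $a^m=1$.
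We call the cosets $x\langle a\rangle$ in $F_m$ \emph{polygons}.
Contracting every polygon to a point turns the Cayley graph of $F_m$ into a tree.

\begin{definition}
An \emph{address} is a concatenation of exactly $m$ words of $\Omega$.
The set $X\subset F_m$ is the union of the polygons $aw\langle a\rangle$, where $w$ runs over all prefixes of addresses, including the empty one.
We denote by $\nu$ the number of these polygons, and by $p\in X$ the identity element.
Define permutations $\alpha,\beta_1,\dots,\beta_r$ of $X$ by
\[
x\alpha=xa,\qquad
x\beta_i=\begin{cases}xb_i&\text{if }xb_i\in X,\\ x&\text{otherwise.}\end{cases}
\]
\end{definition}

Since $\beta_i^2=1$, there is a homomorphism $\lambda\colon F\to\Sym(X)$ with $\lambda(a)=\alpha$ and $\lambda(b_i)=\beta_i$.
The height induces a map $\chi\colon X\to\Z/m\Z$, and we put $X_0=\chi^{-1}(0)$.
It is clear that
\[
\alpha^m=1,\qquad \chi\bigl(x\lambda(w)\bigr)=\chi(x)+h(w),
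\]
and that $\chi$ takes each value exactly once on each polygon. In particular $\abs{X_0}=\nu$.

\begin{lemma}\label{LemTree}
The following hold.
\begin{enumerate}
\item We have $\nu\geq\abs\Omega^m$, $\nu>m$ and $p\beta_1=p$.
\item For every $x\in X_0$ there is a word $w_x$ of height $0$ and type $(m,m)$ such that $p\lambda(w_x)=x$ and all prefixes of $w_x$ have height strictly between $-m$ and $m$.
\item The permutation $(\alpha\beta_1\cdots\beta_r)^m$ acts on $X_0$ as a cycle of length $\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $w$ is a prefix of an address, then $aw$ is reduced, and every maximal power of $a$ in it has exponent of absolute value less than $m/2$.
So $aw$ is a normal form in $F_m$, and different prefixes give different elements.
The elements $aw$ with $w$ a full address all have $\chi=1$, and hence lie in different polygons.
This gives $\nu\geq\abs\Omega^m$.
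An address contains the letter $b$ at least $m$ times, and each occurrence leads into a new polygon, so $\nu>m$.
Every element of $X$ outside $\langle a\rangle$ has a normal form beginning with $ab$.
Thus $b\notin X$, that is, $p\beta_1=p$.

(2) Let $x$ lie in the polygon $aw\langle a\rangle$, and put $w_x=a\,w\,a^{-1-h(w)}$.
This word has height $0$, so it represents $x$.
All its prefixes represent elements of $X$, so $p\lambda(w_x)=x$.
Words of $\Omega$ have height $0$, hence every prefix of $w$ has height at most $\ell/2$ in absolute value.
The prefixes of $w_x$ therefore have height at most $1+\ell/2<m$ in absolute value.
Finally, $w$ consists of at most $m$ words of $\Omega$ and at most $\ell-1$ further letters, and $1+(\ell-1)+(1+\ell/2)\leq m$.

(3) The polygons of $X$ form a subtree of the tree of all polygons.
The edges of this subtree are exactly the transpositions that make up $\beta_1,\dots,\beta_r$.
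Start from $\alpha$, whose cycles are the polygons, and multiply on the right by these transpositions one at a time.
By induction, the cycles of the partial product are the components of the forest formed by the edges used so far, because each new edge joins two different components.
(This is the argument of D\'enes \cite{Den}.)
Hence $\alpha\beta_1\cdots\beta_r$ is a single cycle on $X$.
It increases $\chi$ by $1$, so its $m$-th power is a single cycle on $X_0$.
\end{proof}

\subsection{The product and its modification}

Let $N\geq4m$ be a multiple of $2m$.
For $y\in\Z/N\Z$ define the \emph{slice}
\[
Y_y=\{(y,x)\mid x\in X,\ \chi(x)\equiv-y \pmod m\}\cup\{\infty_y\},
\]
where $\infty_y$ is a new point, and let $Y$ be the disjoint union of the slices.
Each slice has $q=\nu+1$ points.
Integers used as indices of slices are read modulo $N$.
We define an action $\varphi$ of $F$ on $Y$ by
\[
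(y,x)\varphi(w)=\bigl(y-h(w),\,x\lambda(w)\bigr),\qquad \infty_y\,\varphi(w)=\infty_{y-h(w)} .
\]

\begin{remark}
Apart from the points $\infty_y$, which form a copy of the cycle, this is one connected component of the product of the Schreier graph $X$ with the cycle $\Z/N\Z$.
It differs from the tensor product in \cite{GLN} in that only the generator $a$ advances along the cycle.
\end{remark}

Let $o=(0,p)$, and let $\tau$ be the transposition $(\infty_0\ o)$.
By Lemma~\ref{LemTree}, $\varphi(b)$ fixes both of these points, so $\tau\varphi(b)$ is an involution.

\begin{definition}
The homomorphism $\psi\colon F\to\Sym(Y)$ is given by
\[
\psi(a)=\varphi(a),\qquad\psi(b)=\tau\varphi(b),\qquad\psi(b_i)=\varphi(b_i)\quad(i\geq2).
\]
We put $G_N=\psi(F)$.
The \emph{lamp configuration} of a word $w$ is $k(w)=\psi(w)\varphi(w)^{-1}$.
\end{definition}

Let $K=\prod_y\Sym(Y_y)$.
We write $k_y$ for the components of $k\in K$, and call the set of $y$ with $k_y\neq1$ the \emph{support} of $k$.
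The next lemma is the rule by which the lamps change.

\begin{lemma}\label{LemRule}
For every word $w$ we have $k(w)\in K$.
Appending a letter other than $b$ does not change $k(w)$.
If $h(w)=y$, then appending $b$ multiplies $k(w)$ on the right by the transposition $\bigl(\infty_y\ \ o\varphi(w)^{-1}\bigr)$ of the slice $Y_y$.
\end{lemma}
\begin{proof}
The second assertion is immediate.
For the third, we have $k(wb)=k(w)\cdot\varphi(w)\tau\varphi(w)^{-1}$, and $\varphi(w)$ maps $Y_y$ onto $Y_0$ and $\infty_y$ to $\infty_0$.
The first follows by induction on the length of $w$.
\end{proof}

Two words of height $0$ will be used repeatedly:
\[
t=b\,a^m\,b\,a^{-m},\qquad c=(ab_1\cdots b_r)^m\,a^{-m}.
\]
Their lengths are $2m+2$ and $dm$.
In $t$ the letter $b$ is read once at height $0$ and once at height $m$.
Since $\alpha^m=1$, we have $\varphi(t)=1$.
In $c$ the letter $b$ is read only at heights $1,\dots,m$.
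By Lemma~\ref{LemTree}, $\varphi(c)$ permutes the $\nu$ points of $Y_0\setminus\{\infty_0\}$ cyclically.

\subsection{Identification of the group}

For $k\in K$ let $\pi(k)\in(\Z/2\Z)^{\Z/m\Z}$ be the vector whose $j$-th entry is the parity of the permutation $\prod_{y\equiv j\ (\mathrm{mod}\ m)}k_y$.
Let $K_0$ be the kernel of the homomorphism $\pi$.

\begin{lemma}\label{LemLocal}
We have $K_0\subset G_N$.
Moreover, for every $C$ there is a constant $C'$, depending only on $d$, $\Omega$ and $C$, with the following property.
If $N>2C$, then every element of $K_0$ with support in $[-C,C]$ is the image under $\psi$ of a word of length at most $C'$.
\end{lemma}
\begin{proof}
For $y\in\Z$ and $0\leq i<\nu$ put $w=a^yc^i$ and
\[
t_{y,i}=\psi(wtw^{-1})=k(w)\cdot\varphi(w)k(t)\varphi(w)^{-1}\cdot k(w)^{-1}.
\]
The element $k(t)$ has support $\{0,m\}$, and $k(w)_y=1$.
So $t_{y,i}$ lies in $K$, has support $\{y,y+m\}$, and is a transposition on each of these two slices.
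On $Y_y$ it is $\bigl(\infty_y\ \ o\varphi(w)^{-1}\bigr)$.
As $i$ varies we obtain all the transpositions of $Y_y$ that move $\infty_y$, and these generate $\Sym(Y_y)$.

Consider the group generated by $t_{y-m,0}$ and all the $t_{y,i}$.
Its elements with support in $\{y\}$ form a normal subgroup of $\Sym(Y_y)$.
This subgroup contains the commutators $[t_{y,i},t_{y-m,0}]$.
One of them is non-trivial, because $\Sym(Y_y)$ has trivial centre.
Since $q\geq5$, the subgroup contains $\Alt(Y_y)$.

The groups $\Alt(Y_y)$ and the elements $t_{y,0}$ generate $K_0$, which proves the first claim.
In the same way, an element of $K_0$ with support in $[-C,C]$ lies in the group generated by the $t_{y,i}$ with $\abs y\leq C+m$.
This group has order at most $(q!)^{2C+3m+1}$, and its generators are given by words whose lengths are bounded independently of $N$.
The second claim follows.
\end{proof}

\begin{proposition}\label{PropGroup}
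The group $G_N$ is isomorphic to the lamplighter group $\Sym(q)\wr\Z/N\Z$.
In particular,
\begin{equation}\label{EqOrder}
\log\abs{G_N}\geq N\nu m\,(\log\abs\Omega-1).
\end{equation}
\end{proposition}
\begin{proof}
The element $\varphi(b)$ lies in $K$, and its parity on $Y_y$ depends only on $y$ modulo $m$.
As $N/m$ is even, $\varphi(b)\in K_0\subset G_N$.
Hence $\tau\in G_N$.
Together with $K_0$, the conjugates of $\tau$ by powers of $\psi(a)$ generate $K$.
All the $\psi(b_i)$ lie in $K$, while $\psi(a)$ has order $N$ and permutes the slices cyclically.
So $G_N=K\rtimes\langle\psi(a)\rangle$ is the stated wreath product.
Finally, $\log q!\geq\nu(\log\nu-1)\geq\nu(m\log\abs\Omega-1)$ by Lemma~\ref{LemTree}.
\end{proof}

\section{Computation of the diameter}\label{SecDiam}

\subsection{Setting one lamp}

We first show that the lamp at the current height can be put in any state.
This disturbs a few lamps ahead of the lamplighter, but none behind.

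\begin{proposition}\label{PropOneLamp}
Let $w$ be a word of height $y$ and let $\sigma\in\Sym(Y_y)$.
There is a word $u$ of height $0$ and type $\bigl(\nu m,(d+6)\nu m\bigr)$ such that $k(wu)_y=\sigma$, and such that $k(wu)$ agrees with $k(w)$ outside the slices $y,y+1,\dots,y+2m-1$.
\end{proposition}
\begin{proof}
We extend $w$ by pieces of height $0$, and write $w'$ for the word obtained so far.
Every new letter $b$ will be read at one of the heights $y,\dots,y+2m-1$, so the last assertion will follow from Lemma~\ref{LemRule}.
Call $k(w')_y^{-1}\sigma$ the \emph{remainder}.
If $k(w')_y$ is multiplied on the right by a transposition, then the remainder is multiplied on the left by the same transposition.

\emph{First phase: merging the cycles.}
Repeat the following step $\nu$ times.
Put $z=o\varphi(w')^{-1}$.
If $z$ and $\infty_y$ lie in different cycles of the remainder, append $t$.
Then, in either case, append $c$.

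Appending $t$ multiplies $k(w')_y$ by $(\infty_y\ z)$, and so merges the two cycles. It does not change $\varphi(w')$.
Appending $c$ does not change $k(w')_y$.
The successive points $z$ are $o\varphi(c)^{-i}\varphi(w)^{-1}$ for $0\leq i<\nu$, and they exhaust $Y_y\setminus\{\infty_y\}$.
At the end of this phase the remainder is therefore a single cycle
\[
(\infty_y\ z_1\ \dots\ z_\nu).
\]
We have used at most $\nu(dm+2m+2)$ letters.

\emph{Second phase: fetching the points.}
By \eqref{EqStar}, it remains to multiply $k(w')_y$ on the right by $(\infty_y\ z_1),\dots,(\infty_y\ z_\nu)$, in this order.
Let $z$ be the next of these points.
Then $z\varphi(w')=(0,x)$ for some $x\in X_0$.
Append the word
\[
a^m\,w_x^{-1}\,a^{-m}\,b ,
\]
which has height $0$ and type $(m,3m+1)$.
Since $h(w_x)=0$, the prefixes of $w_x^{-1}$ have the same heights as those of $w_x$.
So the letters of $w_x^{-1}$ are read at heights strictly between $y$ and $y+2m$, and they do not affect the slice $Y_y$.
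Under $\varphi$, the three factors $a^m$, $w_x^{-1}$ and $a^{-m}$ act as follows:
\[
(0,x)\mapsto(-m,x)\mapsto(-m,p)\mapsto(0,p)=o .
\]
By Lemma~\ref{LemRule}, the final letter $b$ therefore multiplies $k(w')_y$ by $(\infty_y\ z)$.

In total we have used at most $\nu m$ words of $\Omega^{-1}$ and at most
\[
\nu(dm+2m+2)+\nu(3m+1)\leq(d+6)\nu m
\]
single letters.
\end{proof}

The first phase cannot simply be dropped.
A permutation with many short cycles needs up to about $3\nu/2$ transpositions through $\infty_y$, and fetching all of them would lose a factor $3/2$.

\subsection{Going around the cycle}

\begin{proposition}\label{PropRoute}
There is a constant $C_0$, depending only on $d$ and $\Omega$, such that for all large multiples $N$ of $2m$, every element of $G_N$ is the image under $\psi$ of a word of type
\[
\bigl(N\nu m,\ (d+7)N\nu m+C_0\bigr).
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{LemRule}, the $j$-th entry of $\pi(k(w))$ is the parity of the number of letters $b$ in $w$ that are read at heights congruent to $j$ modulo $m$.
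Hence
\[
\theta(w)=\Bigl(\bigl(\pi(k(w)),\ h(w)\bmod m\bigr),\ \lambda(w)\Bigr)
\]
defines a homomorphism $\theta\colon F\to(\Z/2\Z\wr\Z/m\Z)\times\Sym(X)$.
It does not depend on $N$, and $\theta(a^m)=1$.
Let $Q$ be the order of its image.

Let $g\in G_N$, and choose any word $w_0$ with $\psi(w_0)=g$.
Start from the empty word.
For $y=0,1,\dots,N-2m$ in turn, use Proposition~\ref{PropOneLamp} to make the lamp at $y$ equal to $k(w_0)_y$, and then append $a$.
Step $y$ changes only the slices $y,\dots,y+2m-1$, and $y+2m-1\leq N-1$, so it does not disturb the slices treated earlier.
We obtain a word $w$ of height $N-2m+1$ and type $\bigl(N\nu m,(d+6)N\nu m+N\bigr)$, such that $k(w)$ and $k(w_0)$ agree on the slices $0,\dots,N-2m$.

Next choose a word $v$ of length at most $Q$ with $\theta(wv)=\theta(w_0)$.
Then $h(wv)\equiv h(w_0)\pmod m$.
So there is a multiple $s$ of $m$ with $0\leq s<N$ such that the word $w_1=wva^s$ satisfies $h(w_1)\equiv h(w_0)\pmod N$.
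We still have $\theta(w_1)=\theta(w_0)$.
It follows that
\[
\varphi(w_1)=\varphi(w_0)\qquad\text{and}\qquad\pi(k(w_1))=\pi(k(w_0)).
\]
Thus $g=\kappa\,\psi(w_1)$, where $\kappa=k(w_0)k(w_1)^{-1}\in K_0$.

The word $v$ changes only slices within distance $Q$ of $N-2m+1$, and $a^s$ changes none.
So $\kappa$ has support in $[-C,C]$ with $C=2m+Q$.
By Lemma~\ref{LemLocal}, $\kappa$ is given by a word of length at most $C'$, with $C'$ independent of $N$.
Placing this word in front of $w_1$ gives a word for $g$ of type
\[
\bigl(N\nu m,\ (d+6)N\nu m+2N+Q+C'\bigr),
\]
and $2N\leq N\nu m$.
\end{proof}

\subsection{Cayley graphs of asymptotically minimal diameter}

\begin{theorem}\label{ThmMain}
Let $d\geq3$ and $\varepsilon>0$.
There are integers $q$ and $M$ such that, for every sufficiently large multiple $N$ of $M$, the lamplighter group
\[
G=\Sym(q)\wr\Z/N\Z
\]
has a $d$-regular Cayley graph of diameter at most $(1+\varepsilon)\log_{d-1}\abs G$.
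The generating set consists of an element of order $N$, its inverse, and $d-2$ involutions.
\end{theorem}
\begin{proof}
Let $\ell$ be even and let $\Omega$ be the largest code of length $\ell$.
Take $G=G_N$ and $M=2m$, with the images of the letters under $\psi$ as generators.

We first check that these are $d$ distinct non-trivial elements.
The element $\psi(a)$ has order $N>2$.
For every $i$, the code contains the word $b\,a^{j}\,b_i\,a^{-j}$ with $j=\ell/2-1$, so there is $x\in X$ with $xb_i\in X$.
Choose $y\neq0$ with $(y,x)\in Y$.
Then $\psi(b_i)$ sends $(y,x)$ to $(y,xb_i)$, and neither the identity nor any other $\psi(b_{i'})$ does so.

By Proposition~\ref{PropRoute}, the diameter is at most $N\nu m(\ell+d+7)+C_0$.
Combining this with \eqref{EqOrder} and Lemma~\ref{LemCode}, we get for large $\ell$
\[
\limsup_{N\to\infty}\frac{\diam G_N}{\log\abs{G_N}}
\leq\frac{\ell+d+7}{(\ell-4)\log(d-1)-2\log\ell-1}.
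\]
The right-hand side tends to $1/\log(d-1)$ as $\ell\to\infty$.
It is enough to fix $\ell$ for which it is smaller than $(1+\varepsilon)/\log(d-1)$.
\end{proof}

\begin{corollary}\label{CorRate}
For every $d\geq3$,
\[
\lim_{D\to\infty}\Cay(d,D)^{1/D}=d-1 .
\]
The same limit holds for vertex-transitive graphs.
\end{corollary}
\begin{proof}
The upper bound is \eqref{EqMoore}.
For the lower bound, fix $\varepsilon$.
Given a large $D$, take the largest multiple $N$ of $M$ with $(1+\varepsilon)\log_{d-1}\abs{G_N}\leq D$.
Since $\abs{G_N}=N(q!)^N$, we have $\log_{d-1}\abs{G_N}\geq D/(1+\varepsilon)-O(1)$ as $D\to\infty$.
By Theorem~\ref{ThmMain} the diameter of $G_N$ is at most $D$.
Now let $\varepsilon\to0$.
\end{proof}

\section{Further results}\label{SecFurther}

\subsection{Other invariant metrics}

So far the code was chosen to suit the word length $\abs\gamma$ on $F$.
It can be adapted to other lengths.
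Let $\norm\gamma$ be the distance from $1$ to $\gamma$ in a left-invariant metric on $F$.
Assume that $\abs\gamma\leq A(\norm\gamma+1)$ for some constant $A$, and put
\[
\delta=\limsup_{T\to\infty}\frac1T\log\#\{\gamma\in F\mid\norm\gamma\leq T\}.
\]
Then $0<\delta<\infty$.

\begin{theorem}\label{ThmMetric}
For every $\varepsilon>0$ there is a code such that, for all large multiples $N$ of $2m$, every element of $G_N$ equals $\psi(\gamma)$ for some $\gamma\in F$ with
\[
\norm\gamma\leq\frac{1+\varepsilon}{\delta}\log\abs{G_N}.
\]
\end{theorem}
\begin{proof}
Let $0<\delta'<\delta$.
For arbitrarily large $T$ there are at least $e^{\delta'T}$ non-empty reduced words $u$ with $\norm u\leq T$.
They all have length $O(T)$.
So there is a set $B$ of them, with $\log\abs B\geq\delta'T-O(\log T)$, whose members have the same length, height, first letter and last letter.

For any letters $s,s'$ there is a word $f$ of height $0$ and length at most $6$, ending with $a^{\pm1}$, such that $sfs'$ is reduced.
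Indeed, one of the words $a^{\eta}ba^{-\eta}$ and $a^{\eta}ba^{-2\eta}ba^{\eta}$ with $\eta=\pm1$ will do.
We can therefore choose such words $f_1,f_2,f_3$ so that
\[
\Omega=\{\,b\,f_1\,u\,f_2\,v^{-1}f_3\mid u,v\in B\,\}
\]
is a code.
It has $\abs B^2$ elements, each of norm at most $2T+O(1)$.

By Proposition~\ref{PropRoute} and the triangle inequality, every element of $G_N$ comes from some $\gamma$ with $\norm\gamma\leq N\nu m\,(2T+O(1))+O(C_0)$.
By \eqref{EqOrder}, $\log\abs{G_N}\geq N\nu m\,(2\delta'T-O(\log T))$.
The implied constants do not depend on $T$ or $N$.
Choose $\delta'$ close to $\delta$, then $T$ large, and then $N$ large.
\end{proof}

\subsection{Hyperbolic surfaces}

A closed hyperbolic surface of genus $g$ has diameter at least $\log g-O(1)$, by comparison of areas.
Budzinski, Curien and Petri \cite{BCP} proved that this is asymptotically sharp, by gluing pairs of pants along a random cubic graph.
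We follow their geometric setup and replace the random graph with our Cayley graphs.

Let $H$ be the right-angled hyperbolic hexagon whose three alternate sides $s_1,s_2,s_3$ have length $L$, and let $z_0$ be its centre.
The images of $H$ under the group generated by the reflections in these three sides tile a convex set $\mathcal T$, and the dual graph of the tiling is the cubic tree.
We use the following result of McMullen \cite{McM}, in the form employed in \cite{BCP}.
\emph{The number of centres of tiles within distance $T$ of $z_0$ is $e^{(\delta_L+o(1))T}$ as $T\to\infty$, and $\delta_L\to1$ as $L\to\infty$.}

\begin{corollary}
For every $\varepsilon>0$ there are closed orientable hyperbolic surfaces of arbitrarily large genus $g$ that have diameter at most $(1+\varepsilon)\log g$ and admit a group of $2g-2$ orientation-preserving isometries.
\end{corollary}
\begin{proof}
Take $d=3$.
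Let $b$ act as the half-turn about the midpoint of $s_3$.
Let $a$ act as the rotation about $z_0$ that takes $s_1$ to $s_2$, followed by the half-turn about the midpoint of $s_2$.
The three tiles adjacent to $H$ are $aH$, $a^{-1}H$ and $bH$, so $F$ acts simply transitively on the tiles.
Let $\norm\gamma$ be the distance from $z_0$ to $\gamma z_0$.
The geodesic between these points crosses $\abs\gamma$ of the geodesic segments that separate tiles, and distinct segments are a definite distance apart.
So Theorem~\ref{ThmMetric} applies, with $\delta=\delta_L$.

Since $\psi(b)\neq1$, the kernel of $\psi$ is torsion-free.
The quotient of $\mathcal T$ by this kernel is a compact orientable surface with geodesic boundary, made of $\abs{G_N}$ hexagons of area $\pi$.
Its double $S$ is a closed surface on which $G_N$ acts by orientation-preserving isometries.
By the Gauss--Bonnet formula, $\abs{G_N}=2g-2$.
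Every point of $S$ lies within $2\diam H$ of the centre of a hexagon in the first half.
Given $\varepsilon'>0$, Theorem~\ref{ThmMetric} therefore yields
\[
\diam S\leq\frac{1+\varepsilon'}{\delta_L}\log(2g-2)+4\diam H .
\]
Take $\varepsilon'$ small, $L$ large, and then $N$ large.
\end{proof}

\subsection{Limits and expansion}

\begin{remark}
Spider-web graphs converge in the sense of Benjamini and Schramm to a Cayley graph of a lamplighter group \cite{GLN}.
By contrast, any sequence of $d$-regular Cayley graphs of diameter $(1+o(1))\log_{d-1}n$ converges to the $d$-regular tree.
To see this, suppose that a non-empty reduced word of length $j$ is trivial in the group.
Then no geodesic word contains it.
Of the $(d-1)^{j+1}$ ways to extend a non-empty reduced word by $j+1$ letters, at least one contains it.
So balls grow at a rate of at most $\bigl((d-1)^{j+1}-1\bigr)^{1/(j+1)}<d-1$.
Hence the girth must tend to infinity along the sequence.
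\end{remark}

\begin{remark}
Our graphs are not expanders.
The preimage of half of the cycle under the projection $G_N\to\Z/N\Z$ contains half of the vertices, and only $2\abs{G_N}/N$ edges leave it.
For a fixed code, the Cheeger constant is thus $O(1/\log\abs{G_N})$.
So asymptotically minimal diameter does not force a spectral gap, even among Cayley graphs.
\end{remark}

\end{document}
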